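\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\ent}{\operatorname{Ent}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\err}{\operatorname{err}}

\begin{document}

\title[One force, one solution in every dimension]{One force, one solution for inviscid KPZ growth in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KPZ equation, Burgers equation, random surface, stationary solution, coalescence}
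\subjclass[2020]{60K35, 60H15, 37L40, 82C41}

\begin{abstract}
Consider a surface over $\rr^d$ that grows according to the inviscid KPZ equation and is lifted by random amounts at the points of a space-time Poisson process. We show that in every dimension the surface forgets everything about its initial shape except the average slope. For each slope there is a global solution that attracts all initial data with that slope, and there is exactly one stationary distribution. The optimal paths with a given asymptotic velocity coalesce into a single tree. Results of this kind were previously known on the real line, where the proofs rely on planarity.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}
Fix an integer $d\ge1$ and a probability density $\rho$ on $\rr$ that has bounded variation and vanishes outside $[0,1]$. Let $\Pi$ be a Poisson point process of unit intensity on $\rr\times\rr^d$, the first coordinate being time. Attach to the points $P\in\Pi$ i.i.d.\ marks $z_P$ with density $\rho$. A \emph{path} is an absolutely continuous map $\gamma:[s,t]\to\rr^d$, and its \emph{energy} is $\ce(\gamma):=\int_s^t|\gamma'(r)|^2dr$.

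Let $g:\rr^d\to\rr$ be continuous, with at most linear growth. The surface that has height $g$ at time $s$ is defined to have, at time $t>s$, the height
\begin{align}\label{evolve}
\Phi_{s,t}g(x):=\sup_{\gamma:\,\gamma(t)=x}\biggl(g(\gamma(s))+\sum_{\substack{P=(r,\gamma(r))\in\Pi\\ s\le r<t}}z_P-\ce(\gamma)\biggr).
\end{align}
Without the sum, this is the Hopf--Lax formula for $\partial_tf=\frac14|\nabla f|^2$, the deterministic KPZ equation with zero viscosity. The sum lifts the surface by $z_P$ at each point $P$. The rule \eqref{evolve} has the following properties.
\begin{itemize}
\item {\it Equivariance and monotonicity.} Adding a constant to $g$ adds the same constant to $\Phi_{s,t}g$, and raising $g$ cannot lower $\Phi_{s,t}g$.
\item {\it Euclidean symmetry.} The law of the evolution is invariant under isometries of space and translations of time.
\item {\it Shear symmetry.} The law of $\Pi$ is invariant under the maps $(t,x)\mapsto(t,x+tq)$, $q\in\rr^d$.
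\end{itemize}
The first two items are the continuum forms of the structural assumptions in Chatterjee's study of deterministic growth~\cite{cha21}. The third is the Galilean invariance of the KPZ equation.

We say that $g$ has \emph{slope} $\theta\in\rr^d$ if $g(x)=\theta\cdot x+o(|x|)$ as $|x|\to\infty$. Our main result says that after a long time, the shape of the surface is determined by its slope and the noise.

\begin{thm}[One force, one solution]\label{mainthm}
For every $d\ge1$ and $\theta\in\rr^d$ there is a random function $h_\theta:\rr\times\rr^d\to\rr$, determined by the marked process $\Pi$, such that $h_\theta(0,0)=0$ and almost surely the following hold.
\begin{enumerate}
\item[(a)] For every $t$, the function $h_\theta(t,\cdot)$ is continuous and has slope $\theta$. For all $s<t$, we have $h_\theta(t,\cdot)=\Phi_{s,t}h_\theta(s,\cdot)$.
\item[(b)] Let $T_n\to\infty$, and let $g_n$ be any continuous functions such that
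\begin{align}\label{basin}
\lim_{n\to\infty}\sup_{x\in\rr^d}\frac{|g_n(x)-\theta\cdot x|}{T_n+|x|}=0.
\end{align}
Then for every bounded set $D\subseteq\rr\times\rr^d$ and all sufficiently large $n$,
\[
\Phi_{-T_n,t}\,g_n(x)-\Phi_{-T_n,0}\,g_n(0)=h_\theta(t,x)\quad\text{for all }(t,x)\in D.
\]
\end{enumerate}
\end{thm}

Condition \eqref{basin} holds if all $g_n$ are equal to one function with slope $\theta$. Part (b) also gives uniqueness. If $h$ is a solution defined for all times, and the functions $h(-T_n,\cdot)-h(-T_n,0)$ satisfy \eqref{basin} for some $T_n\to\infty$, then $h-h_\theta$ is constant.

Let $\mathcal{H}_\theta$ be the set of continuous functions with slope $\theta$ that vanish at the origin. A probability measure $\nu$ on $\mathcal{H}_\theta$ is \emph{stationary} if $\Phi_{0,t}g-\Phi_{0,t}g(0)$ has law $\nu$ for all $t>0$ whenever $g$ has law $\nu$ and is independent of $\Pi$.

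\begin{cor}\label{maincor}
The law $\nu_\theta$ of $h_\theta(0,\cdot)$ is the only stationary measure on $\mathcal{H}_\theta$. Take any $g,g'\in\mathcal{H}_\theta$ and any compact $D\subseteq\rr^d$. As $t\to\infty$, the law of $\Phi_{0,t}g-\Phi_{0,t}g(0)$ on $D$ converges in total variation to the corresponding marginal of $\nu_\theta$. Moreover, the probability that $\Phi_{0,t}g-\Phi_{0,t}g'$ is constant on $D$ tends to one.
\end{cor}

Both results come from a statement about optimal paths. A \emph{backward ray} from $(t,x)$ is a map $\gamma:(-\infty,t]\to\rr^d$ with $\gamma(t)=x$, each finite piece of which maximizes the collected marks minus the energy among paths with the same endpoints.

\begin{thm}[Coalescence]\label{raythm}
For every $d\ge1$ and $q\in\rr^d$, the following holds almost surely. From every point of $\rr\times\rr^d$ there is a backward ray with $\gamma(r)/r\to q$ as $r\to-\infty$, and any two such rays coincide at all sufficiently early times.
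\end{thm}

The motivation comes from the program begun in~\cite{cha21}. That paper shows that smooth monotone growth rules without noise have the deterministic KPZ equation as their common scaling limit, and it names growth with noise in dimensions above one as the eventual goal. The sequel~\cite{cha22} proves that the gradient of a noisy surface has a stationary distribution, for a class of lattice rules in any dimension, and leaves open whether the gradient converges in law. For randomly forced Hamilton--Jacobi equations, Bakhtin and Khanin~\cite{bk18} conjectured that there is one global solution for each slope in every dimension. Theorem~\ref{mainthm} and Corollary~\ref{maincor} settle both questions for the rule \eqref{evolve}, with no smallness assumption on the noise.

The proof uses the shear symmetry and the absence of viscosity. It does not cover the lattice rules of~\cite{cha21,cha22} or the viscous equation, and it gives no rate of convergence.

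\subsection{Examples}
The marks may be uniform on an interval, or have any bounded unimodal density on $[0,1]$. By a linear change of space, time and height, the results extend to any intensity of $\Pi$, to marks supported in any bounded subinterval of $[0,\infty)$, and to any positive definite quadratic form in place of $|\gamma'|^2$.

The initial data need not be smooth, stationary or Lipschitz. A flat surface, the surface $-|x|^{0.99}$, and a typical sample of a fractional Brownian field all have slope zero. Driven by the same noise, they eventually differ by constants on any given ball, with high probability.

If $f$ evolves by \eqref{evolve}, then $u=-\frac12\nabla f$ solves the inviscid Burgers equation $\partial_tu+(u\cdot\nabla)u=0$ away from the forcing points. Corollary~\ref{maincor} gives a unique stationary law for this potential flow on $\rr^d$ for each mean velocity.

Theorem~\ref{raythm} may be contrasted with a system of coalescing random walks, which forms infinitely many trees when $d\ge3$. The rays form one tree in every dimension, because a region of unusually good noise attracts all of them at once.

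\subsection{Literature on stationary KPZ growth}
The KPZ equation was introduced in~\cite{kpz86}. For the inviscid equation on a compact space, the one force, one solution principle was proved by E, Khanin, Mazel and Sinai~\cite{ekms00} on the circle, and by Iturriaga and Khanin~\cite{ik03} in higher dimensions.

The closest earlier work is that of Bakhtin, Cator and Khanin~\cite{bck14}, who established the principle for the Poisson model with $d=1$ and unit marks. It has since been proved on the line for kick forcing~\cite{bakhtin16}, with viscosity~\cite{bl19,dgr21}, and for the KPZ equation with white noise~\cite{jrs22}. These proofs use the order of the real line. In the inviscid case it enters through the planar arguments of Newman~\cite{newman95} and Licea and Newman~\cite{ln96} for uniqueness and coalescence of rays. Existence of rays does not need planarity, as Howard and Newman~\cite{hn01} showed for Euclidean first-passage percolation.

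Less is known on $\rr^d$ for $d\ge2$. For viscous models with weak noise in $d\ge3$, stationary solutions come from the martingale theory of directed polymers~\cite{kifer97}. Dunlap~\cite{dunlap20} proved existence of stationary solutions of the viscous Burgers equation in $d=2,3$. We know of no earlier uniqueness theorem for spatially homogeneous forcing in $d\ge2$ outside the weak disorder regime.

Our proof borrows several ideas. The straightness estimate is Newman's~\cite{newman95}. Controlling the mean of a passage time by its upper tail goes back to Alexander~\cite{alexander97}. Working at record scales is an idea of Basu, Sidoravicius and Sly~\cite{bss23}; see also~\cite{ab26} for recent fluctuation bounds in rotationally invariant models. Our scales are P\'olya peaks~\cite{ds72}. The BK inequality is a standard way to bound the weight of disjoint paths in planar last-passage percolation~\cite{bghh22}. We also need a lower bound on fluctuations. The bounds in~\cite{np95,bc20,elboim24} are planar, so we prove one below. It uses the monotonicity of gradient Gibbs measures~\cite{sheffield05} and the argument of Dekking and Host~\cite{dh91}.

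\section{Proof of the main result}
\subsection{Passage times}\label{basicsec}
Throughout this section we reverse the direction of time, so that rays run towards $+\infty$. This does not change the law of $\Pi$. The letters $C$ and $c$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $d$, $\rho$ and the parameter $p$ introduced below. We work with completed $\sigma$-algebras, so that events asserting the existence of paths are measurable.

For a path $\gamma$ on $[s,t]$, write $P\in\gamma$ if $P=(r,\gamma(r))\in\Pi$ with $s<r\le t$. Let $N(\gamma)$ be the number of such points, and define the \emph{score}
\[
S(\gamma):=\sum_{P\in\gamma}z_P-\ce(\gamma).
\]
For $P=(s,x)$ and $P'=(t,y)$ with $s<t$, let $G(P;P')=G(s,x;t,y)$ be the supremum of the scores of paths from $P$ to $P'$. A maximizer is a \emph{geodesic}. A \emph{ray} is a map on $[s,\infty)$ whose finite pieces are geodesics, and it is \emph{vertical} if $\gamma(t)/t\to0$. We begin with a crude bound.

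\begin{lmm}\label{crude}
Let $(w_P)_{P\in\Pi}$ be i.i.d.\ nonnegative marks with $m:=\ee e^{w_P}<\infty$, and let $\kappa>0$. There is $b=b(m,\kappa,d)$ such that for all $t>0$,
\[
\ee\exp\sup_\gamma\biggl(\sum_{P\in\gamma}w_P-\kappa\ce(\gamma)\biggr)\le2e^{bt},
\]
where $\gamma$ ranges over paths on $[0,t]$ with $\gamma(0)=0$.
\end{lmm}
\begin{proof}
Bound the supremum of the exponentials by the sum over polygonal paths through finite sequences of points of $\Pi$. Apply the Mecke formula and integrate out the spatial coordinates. With $r_0=0$, the expectation is at most
\begin{align*}
&\sum_{n\ge0}m^n\int_{0<r_1<\cdots<r_n\le t}\prod_{i=1}^n\biggl(\frac{\pi(r_i-r_{i-1})}{\kappa}\biggr)^{d/2}dr\\
&\qquad\le e^{bt}\sum_{n\ge0}\biggl(m\int_0^\infty e^{-br}\biggl(\frac{\pi r}{\kappa}\biggr)^{d/2}dr\biggr)^n.
\end{align*}
Choose $b$ so that the last bracket is at most $1/2$.
\end{proof}

Take $w_P=1$ and $\kappa=1/2$, and extend paths backwards to a common starting point. We find that almost surely, $N(\gamma)-\ce(\gamma)/2$ is bounded above over paths with bounded starting points and durations. So paths of this kind whose scores are bounded below have bounded energy, and only finitely many points of $\Pi$ are available to them. Consequently geodesics exist and are polygonal, with corners in $\Pi$. The function $G(s,x;t,y)$ is continuous in $x$ and upper semicontinuous in $y$. It is jointly continuous in $(x,y)$ unless a point of $\Pi$ has time $t$. Since the marks have a density, almost surely any two points of $\Pi$ are joined by a unique geodesic.

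For three points with increasing times,
\begin{align}\label{super}
G(P_0;P_2)\ge G(P_0;P_1)+G(P_1;P_2),
\end{align}
with equality if $P_1$ lies on a geodesic from $P_0$ to $P_2$. Passage times over disjoint time intervals are independent. So $G_t:=G(0,0;t,0)\ge0$ has a superadditive mean, and by Lemma~\ref{crude},
\[
v:=\lim_{t\to\infty}\ee G_t/t=\sup_{t>0}\ee G_t/t\in(0,\infty).
\]
Define the \emph{excess}
\[
X(s,x;t,y):=G(s,x;t,y)+\frac{|y-x|^2}{t-s}-v(t-s),\qquad X_t:=X(0,0;t,0).
\]
The straight segment shows that $X(s,x;t,y)\ge-v(t-s)$. The quantity $\ce(\gamma)-|y-x|^2/(t-s)$ does not change when an affine function is added to $\gamma$. Hence the law of the field $X$ is invariant under translations and shears. In particular, $X(s,x;t,y)$ has the law of $X_{t-s}$.

\subsection{The moment exponent}
By \eqref{super}, the function $t\mapsto\ee e^{KX_t}$ is supermultiplicative for each $K>0$. Thus
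\begin{align}\label{gammadef}
\Gamma(K):=\lim_{t\to\infty}\frac1t\log\ee e^{KX_t}=\sup_{t>0}\frac1t\log\ee e^{KX_t}.
\end{align}
The function $\Gamma$ is finite by Lemma~\ref{crude}, and nonnegative by Jensen's inequality. It is convex, hence continuous. All the scales in the proof will be read off from its behavior near zero.

\begin{lmm}\label{quadratic}
For $0<K\le1$, we have $\Gamma(K)\le CK^2$.
\end{lmm}
\begin{proof}
Write $\ent(Y):=\ee Y\log Y-\ee Y\log\ee Y$. Wu's inequality~\cite{wu00}, combined with the Mecke formula, says that a functional $F$ of a Poisson process satisfies
\[
\ent(e^F)\le\ee\biggl[e^F\sum_{P\in\Pi}(e^{-D_P}+D_P-1)\biggr],\qquad D_P:=F(\Pi)-F(\Pi\setminus\{P\}).
\]
Take $F=KG_t$ and let $\gamma$ be a geodesic. Then $0\le D_P\le K1_{\{P\in\gamma\}}$. Since $S(\gamma)\ge0$, we have $\ce(\gamma)\le N(\gamma)$. So $N(\gamma)\le Y:=\sup(2N-\ce)$, the supremum being as in Lemma~\ref{crude}. By the variational formula for entropy,
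\[
\ent(e^F)\le\frac{K^2}{2}\ee[e^FY]\le\frac{K^2}{2}\bigl(\ent(e^F)+\ee e^F\log\ee e^Y\bigr).
\]
Thus $\ent(e^F)\le CK^2t\,\ee e^F$ for $t\ge1$. This says that $K^{-1}\log\ee e^{KG_t}$ has derivative at most $Ct$. Integrating from $0$ and using $\ee G_t\le vt$ gives the result.
\end{proof}

We will often change units. Working \emph{in the units $(a,\tau)$} means dividing heights by $a$, times by $\tau$, and distances by $\sqrt{a\tau}$. Energies are then divided by $a$, so the model keeps its form, with a new intensity and new marks. We keep the same letters in the new units. The constant $v$ is replaced by $v\tau/a$, and $\Gamma(K)$ by $\tau\Gamma(K/a)$.

The \emph{cells} of side $\delta$ are the cubes $Q_z:=\delta(z+[-\frac12,\frac12]^d)$, $z\in\zz^d$. Let
\[
M(H,\delta):=\max_{x,y\in Q_0}X(0,x;H,y),\qquad D_z:=\max_{x\in Q_0,\,y\in Q_z}G(0,x;H,y)-vH.
\]
By shear invariance, the maximum of $X(s,x;s+H,y)$ over any pair of cells has the law of $M(H,\delta)$. A similar statement holds for the minimum. We write $x^\pm:=\max\{\pm x,0\}$.

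\begin{lmm}\label{cells}
In any units, the following hold for $0<\delta\le1$, $H\ge1/2$ and $K>0$, with a constant $C_d$ that depends only on $d$.
\begin{enumerate}
\item[(a)] We have $e^{H\Gamma(K)}\le\sum_z\ee e^{KD_z}$.
\item[(b)] Let $M:=M(H,3\delta)$. There is a coupling in which
\[
X_{H+2\delta}\ge M+X'+X''-C_d\delta,
\]
where $X'$ and $X''$ have the law of $X_\delta$ and are independent of $M$. Hence
\[
\ee e^{KM}\le\exp\bigl((H+2\delta)\Gamma(K)+K(2\ee X_\delta^-+C_d\delta)\bigr).
\]
\end{enumerate}
\end{lmm}
\begin{proof}
Summing over the cells visited by the geodesic at the times $H,2H,\ldots$ gives $\ee e^{KX_{nH}}\le(\sum_z\ee e^{KD_z})^n$. This proves (a).

For (b), let $(x,y)$ be a maximizer for $M$, chosen as a function of the noise in $(0,H]$. Apply \eqref{super} to the points $(-\delta,0)$, $(0,x)$, $(H,y)$ and $(H+\delta,0)$. The polygon through them has energy at most $C_d\delta$. Given the noise in $(0,H]$, the excesses of the two outer pieces have the law of $X_\delta$. The last claim follows from \eqref{gammadef} and the conditional Jensen inequality.
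\end{proof}

\subsection{Plan of the proof}
Suppose that some path across a time slab has an unusually high score. A vertical ray starting nearby could follow that path, so its own score must be nearly as high. If two such rays share no point of $\Pi$, there are two disjoint paths with high scores. The BK inequality makes this much less likely than the existence of one such path, provided that $2\Gamma(K/2)<\Gamma(K)$ at the relevant value of $K$. So rays meet with positive probability. To deduce that they meet almost surely, we need this probability to stay bounded below along an unbounded sequence of scales.

Such scales are described by the following definition. For $p\ge2$, let
\[
\omega(K):=\max\{K^{3/2},K^p\}.
\]
A pair $(\lambda,\tau)$ with $0<\lambda\le1$ and $\tau>0$ is \emph{$p$-admissible} if, in the original units,
\begin{align}\label{admissible}
\tau\le\lambda^{-p}\quad\text{and}\quad\tau\Gamma(K\lambda)\le\omega(K)\ \text{ for all }0<K\le1/\lambda.
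\end{align}
We then call $(1/\lambda,\tau)$ \emph{admissible units}. In these units, $\Gamma(K)\le\omega(K)$ for $K\le1/\lambda$.

Subsections~\ref{lowersec} and~\ref{straightsec} give estimates for passage times and rays that hold uniformly over admissible units. Subsections~\ref{polysec} and~\ref{scalesec} show that there are arbitrarily large admissible units in which $\Gamma(1)=1$. For this we must exclude the possibility that $\Gamma$ vanishes near zero, as it does on a tree. The BK argument is carried out in Subsection~\ref{coalsec}, and $h_\theta$ is constructed in Subsection~\ref{finalsec}.

\subsection{Lower tails from upper tails}\label{lowersec}
Let $\zeta(t):=\max\{t^{2/3},t^{1/p}\}$, so that $\omega(1/\zeta(t))=1/t$. In admissible units, \eqref{gammadef} gives $\ee e^{X_t/\zeta(t)}\le e$ for $t\ge\lambda^p$. We now show that the lower tail lives on the same scale.

\begin{prop}\label{lowertail}
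There is a constant $A$, depending only on $p$, $d$ and $\rho$, such that in any $p$-admissible units and for all $t>0$,
\[
\ee\exp\bigl(X_t^-/A\zeta(t)\bigr)\le2.
\]
\end{prop}
\begin{proof}
Let $v_0$ be the value of $v$ in the original units. For $t\le\lambda^p$, we have
\[
X_t^-\le v_0\lambda\tau t\le v_0\lambda^{1-p}t\le v_0\zeta(t),
\]
so the claim holds if $A\ge2v_0$. By induction, it suffices to prove it at a time $t\ge\lambda^p$, assuming that it holds at all times up to $t/2$.

Make a further change to the units $(A\zeta(t),t)$. Since $\zeta(rt)\le r^{1/p}\zeta(t)$ for $r\le1$, we now have
\begin{align}\label{hyp}
\Gamma(A)\le1\quad\text{and}\quad\ee\exp(r^{-1/p}X_r^-)\le2\ \text{ for }r\le1/2.
\end{align}
We must show that $\ee\exp(X_1^-)\le2$ if $A$ is large enough, depending only on $p$ and $d$.

Let $n:=\lceil2^p\rceil$. Since $X_1$ dominates a sum of $n$ independent copies of $X_{1/n}$, we have $\ee\exp(2X_1^-)\le2^n$. By the Cauchy--Schwarz inequality, it is therefore enough to show that $\pp(X_1<-4\eta)\le3\eta$ for a small $\eta\in(0,1)$ that depends only on $p$. Choose $\delta\le1/4$ with $C_d\delta\le\eta$ and $2\exp(-\eta\delta^{-1/p})\le\eta$. Let $\ell:=1-2\delta$ and $M:=M(\ell,3\delta)$. By Lemma~\ref{cells}(b) and \eqref{hyp}, it suffices to prove that $\pp(M\le-\eta)\le\eta$.

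First we bound $M^+$. Cover the cube in the definition of $M$ by $n'$ cells of side $\delta'\le\delta$, and put $\ve':=2(\delta')^{1/p}+C_d\delta'$. Lemma~\ref{cells}(b) and \eqref{hyp} give $\ee e^{AM(\ell,\delta')}\le e^{1+A\ve'}$. So for $K\le A$,
\[
\ee e^{KM^+}\le(\ee e^{AM^+})^{K/A}\le(1+e(n')^2)^{K/A}e^{K\ve'}.
\]
Given $K$, we may choose $\delta'$ small and then $A$ large so that
\begin{align}\label{pospart}
\ee e^{KM^+}\le1+\eta/4.
\end{align}

Now suppose that $\pp(M\le-\eta)>\eta$. If $K\ge2$, $e^{-K\eta}\le1/4$ and \eqref{pospart} holds, then
\begin{align}\label{loss}
\ee e^{KM}\le\ee e^{KM^+}-\tfrac34\eta\le1-\eta/2.
\end{align}
We apply Lemma~\ref{cells}(a) with cells of side $\delta$ and $H=m\ell$, where $m$ is an integer. The variable $D_z$ is the maximum of
\[
\sum_{j=1}^mX((j-1)\ell,x_{j-1};j\ell,x_j)-\frac1\ell\sum_{j=1}^m|x_j-x_{j-1}|^2
\]
over sequences with $x_0\in Q_0$ and $x_m\in Q_z$. Call a sequence \emph{slow} if the subtracted term is less than $\delta^2/m$.

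A slow sequence stays within distance $\delta$ of $x_0$, and hence in $3Q_0$. So slow sequences occur for at most $3^d$ values of $z$. By \eqref{loss} and independence, they contribute at most $3^d(1-\eta/2)^m$ to $\sum_z\ee e^{KD_z}$.

For the other sequences, half of the subtracted term gives a factor $e^{-K\delta^2/2m}$. We use the other half to sum over the cells containing $x_1,\ldots,x_m$. By \eqref{pospart}, their contribution is at most $e^{-K\delta^2/2m}(2C')^m$, where
\[
C':=\sum_z\max_{x\in Q_0,\,y\in Q_z}e^{-|x-y|^2}<\infty.
\]

Choose $m$ so that the first contribution is at most $1/4$. Then choose $K$ so that the second is at most $1/4$, and finally $A$ so that \eqref{pospart} holds. Lemma~\ref{cells}(a) gives $\Gamma(K)<0$, which is impossible.
\end{proof}

\subsection{Straightness of geodesics}\label{straightsec}
In this subsection we work in $p$-admissible units, with cells of side $1$. The constants do not depend on the choice of admissible units. We first make the tail bounds uniform over a pair of cells.

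\begin{lmm}\label{celltail}
For $t\ge1$ and $0<K\le\min\{2,1/\lambda\}$, we have $\ee e^{KM(t,1)}\le Ce^{t\Gamma(K)}$. For $t\ge1$ and $u\ge0$,
\[
\pp\Bigl(\max_{x,y\in Q_0}|X(0,x;t,y)|\ge ut^{2/3}\Bigr)\le Ce^{-cu}.
\]
\end{lmm}
\begin{proof}
The first claim follows from Lemma~\ref{cells}(b) with $\delta=1$ and Proposition~\ref{lowertail}. Taking $K=t^{-2/3}$ in it gives the upper tail in the second claim.

For the lower tail, let $x_k$ and $y_k$ be points of $2^{-k}\zz^d$ nearest to $x$ and $y$. Join $(0,x)$ to $(t,y)$ through the points $(2^{-k},x_k)$ and $(t-2^{-k},y_k)$, $k\ge2$. This polygon has energy at most $C$. So by \eqref{super}, $X(0,x;t,y)+C$ is at least the sum of the excesses of its pieces. (Use finitely many pieces, and note that the two end pieces have scores at least $-C2^{-k}$.)

As $x$ and $y$ vary, there are at most $C2^{kd}$ possible pieces of duration $2^{-k-1}$, and at most $C$ possible middle pieces. By Proposition~\ref{lowertail} and a union bound, the following holds with probability at least $1-Ce^{-u}$. Every piece of duration $2^{-k-1}$ has excess at least $-A2^{-k/p}(u+(d+1)k)$, and every middle piece has excess at least $-Aut^{2/3}$. Summing over $k$ completes the proof.
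\end{proof}

Define
\[
\err(t,x,y):=t^{3/4}\biggl(1+\frac{|x|^2+|y|^2}{t^2}\biggr).
\]
Let $\mathcal{R}_T$ be the event that $|X(s,x;t,y)|\le\err(t,x,y)$ for all $x,y\in\rr^d$ and all integers $s,t$ with $t\ge T$ and $0\le s\le3t/4$. It depends only on the noise at positive times.

\begin{lmm}\label{regular}
As $T\to\infty$, we have $\pp(\mathcal{R}_T)\to1$, uniformly over $p$-admissible units. On $\mathcal{R}_T$, we have $|X(s,x;t,y)|\le B\err(t,x,y)$ for all $x,y$ and all real $s,t$ with $t\ge T+8$ and $0\le s\le t/2$. Here $B$ is a constant that may depend on the units.
\end{lmm}
\begin{proof}
Fix integers $s,t$ as above, with $t\ge4$, and cells $Q_z,Q_{z'}$. By Lemma~\ref{celltail}, the inequality fails somewhere on $Q_z\times Q_{z'}$ with probability at most
\[
C\exp\bigl(-ct^{1/12}(1+(|z|^2+|z'|^2)/t^2)\bigr).
\]
The sum over $z$, $z'$ and $s$ is at most $Ct^{2d+1}e^{-ct^{1/12}}$, which is summable in $t$.

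A path that stands still has nonnegative score. So for real $s$ and $t$,
\[
G(\lceil s\rceil,x;\lfloor t\rfloor,y)\le G(s,x;t,y)\le G(\lfloor s\rfloor,x;\lceil t\rceil,y).
\]
Rounding changes the other two terms in the definition of $X$ by at most $2v+C|y-x|^2/t^2$. This gives the second claim.
\end{proof}

The next lemma is deterministic. Part (b) limits what a ray can gain from the choice of its starting point.

\begin{lmm}\label{straight}
Let $\mathbb{T}$ be $\zz$ or $\rr$. Suppose that $|X(s,x;t,y)|\le B\err(t,x,y)$ for all $x,y$ and all $s,t\in\mathbb{T}$ with $t\ge T_0$ and $0\le s\le t/2$. Then there are $C_B$ and $T_B$, depending only on $B$, such that the following hold for all $s,t\in\mathbb{T}$ with $t\ge\max\{T_0,T_B\}$ and $0\le s\le t/2$.
\begin{enumerate}
\item[(a)] Let $\gamma$ be a geodesic from $(s,x)$, defined up to a time $t'\in\mathbb{T}$ with $t'\ge2t$. Put $u(r):=(\gamma(r)-x)/(r-s)$. Then
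\[
|u(t)|\le2|u(t')|+C_Bt^{-1/8}(1+|x|/t).
\]
\item[(b)] Let $\gamma$ be a vertical ray from $(s,x)$, and let $P:=(t,\gamma(t))$. Then for all $x'$,
\[
G(s,x;P)-G(s,x';P)\le\frac{|x-x'|^2}{t-s}+C_Bt^{7/8}\biggl(1+\frac{|x|^2+|x'|^2}{t^2}\biggr).
\]
\end{enumerate}
\end{lmm}
\begin{proof}
Choose times $t=t_0<\cdots<t_n=t'$ in $\mathbb{T}$ with $2\le t_{k+1}/t_k\le4$. Put $P_k:=(t_k,\gamma(t_k))$, $u_k:=u(t_k)$ and $U:=\max_k|u_k|$. Equality in \eqref{super} gives
\[
\frac{(t_k-s)(t_{k+1}-s)}{t_{k+1}-t_k}|u_k-u_{k+1}|^2=X(s,x;P_k)+X(P_k;P_{k+1})-X(s,x;P_{k+1}).
\]
The fraction is at least $t_k/2$. The right side is at most $C_Bt_k^{3/4}(1+|x|/t+U)^2$. Taking square roots and summing over $k$, we get
\[
U\le|u_n|+C_Bt^{-1/8}(1+|x|/t+U).
\]
This proves (a) if $T_B$ is large enough.

For a vertical ray, let $t'\to\infty$ to get $|u(t)|\le C_Bt^{-1/8}(1+|x|/t)$. The left side of (b) equals
\[
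X(s,x;P)-X(s,x';P)+\frac{|x-x'|^2}{t-s}+2(x-x')\cdot u(t).
\]
Inserting the bounds on $X$ and $u(t)$ proves (b).
\end{proof}

\subsection{Fluctuations in a polytope}\label{polysec}
Given a geodesic and the marks that are not on it, the marks on it will turn out to be uniformly distributed in a polytope. This subsection gives a lower bound on the variance of their sum. It makes no reference to $\Pi$.

Let $N\ge4$, and let $\ck\subseteq\rr^N$ be a polytope with nonempty interior, defined by inequalities of the form
\begin{align}\label{polytope}
l_i\le\xi_i\le r_i\quad(1\le i\le N),\qquad\sum_{a<i\le b}\xi_i\ge B(a,b)\quad(0\le a<b\le N).
\end{align}
We call the inequalities of the second kind \emph{walls}. Let $\xi$ be uniformly distributed in $\ck$. For a set of indices $I$, write $\xi_I:=(\xi_i)_{i\in I}$ and $U_I:=\sum_{i\in I}\xi_i$. Let $U$ be the sum of all the coordinates, and let
\[
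V(I):=\ee\var(U\mid\xi_{I^c}).
\]
Note that $V$ is increasing in $I$, and that $V(I)\le\var U$.

For $1\le s\le N$, let $\ck_s$ be the set of $(\xi_{s+1},\ldots,\xi_N)$ that satisfy those inequalities in \eqref{polytope} which involve only these coordinates. Define
\[
\psi_s(\xi):=\frac{\vol\{y:(\xi_1,\ldots,\xi_s,y)\in\ck\}}{\vol\ck_s}\le1,
\]
with $\psi_N:=1$. The number $1/\psi_s$ measures how strongly the first $s$ coordinates constrain the others.

\begin{prop}\label{polyprop}
Suppose that $\ee[1/\psi_s]\le N^\Lambda$ for all $s$, where $\Lambda\ge1$. Let $n:=\lfloor\log_4N\rfloor$. There is $c_\Lambda>0$, depending only on $\Lambda$, such that
\[
\log\var U\ge c_\Lambda n+4^{-n}\sum_{i=1}^{4^n}\log V(\{i\}).
\]
\end{prop}

We use two classical facts. Marginals of log-concave functions are log-concave~\cite{prekopa73}. Also, if a nonnegative function satisfies $f(x)f(y)\le f(x\wedge y)f(x\vee y)$, then so do its marginals~\cite{kr80}. Together they give the following coupling.

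\begin{lmm}\label{shift}
Let $J$ be an interval of indices and let $Z$ be a set of indices disjoint from $J$. Put $F^2:=\ee\var(U_J\mid\xi_Z)$. For any $h>0$, there is a coupling of two uniform points $\xi,\xi'$ of $\ck$ such that the following holds with probability at least $1-2h/F$:
\[
\xi'_Z=\xi_Z,\qquad U'_J=U_J+h,\qquad0\le U'_{J'}-U_{J'}\le h
\]
for every initial or final segment $J'$ of $J$. Also, the density of $U$ is at most $2/\sqrt{\var U}$.
\end{lmm}
\begin{proof}
The density $f(u,z)$ of $(U_J,\xi_Z)$ is log-concave. Let $L(y,z)$ be the length of the interval $\{u:f(u,z)>y\}$, and put
\[
g(h):=\iint\min\{f(u,z),f(u+h,z)\}\,du\,dz=\int\!\!\int_0^\infty(L(y,z)-h)^+dy\,dz.
\]
Let $\kappa:=\int\sup_uf(u,z)\,dz$. The second formula shows that $g(0)=1$, $g'(0+)=-\kappa$ and $g(h)\ge1-\kappa h$. The first shows that $g$ is log-concave, so $g(h)\le e^{-\kappa h}$. Measuring $U_J$ from a mode of its conditional density, we get
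\[
F^2\le\iint\frac{L(y,z)^3}{3}\,dy\,dz=2\int_0^\infty hg(h)\,dh\le\frac{2}{\kappa^2}.
\]
Thus $\kappa\le2/F$. With $Z=\emptyset$ and $J=\{1,\ldots,N\}$, this is the density bound. In general, it lets us couple $(U_J+h,\xi_Z)$ and $(U'_J,\xi'_Z)$ so that they agree with probability $g(h)\ge1-2h/F$.

It remains to couple the other coordinates on this event. Write $J=(a,b]$, and introduce variables $W_0,\ldots,W_N$ with $W_i-W_{i-1}=\xi_i$. Fixing $\xi_Z$ ties some consecutive variables together. Keep one variable from each tied group, including $W_a,\ldots,W_b$. Every inequality in \eqref{polytope} bounds a difference of two of these variables. So the feasible set is closed under coordinatewise maxima and minima, and under adding a constant to all variables.

By the second classical fact, the conditional law of one variable, given some others, is increasing in their values in the likelihood ratio order. Its quantiles are therefore monotone in these values. They also shift by $h$ when all these values do.

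Start with $(W_a,W_b)=(0,U_J)$ and $(W'_a,W'_b)=(0,U_J+h)$. Sample the remaining variables one at a time, using the same quantile for $W$ and $W'$. By induction, $W_i\le W'_i\le W_i+h$ for every $i$. This gives the claim for initial segments of $J$, and the claim for final segments follows by subtraction.
\end{proof}

Let $R_s:=-\log\psi_s\ge0$, and let $m(I):=\min_{s\in I}R_s$. Consider an interval $I$ that is the union of four consecutive nonempty intervals $J_1,J_2,J_3,J_4$. Call it \emph{$\ve$-flat} if $V(J_j)\ge(1-\ve)V(I)$ for $j=1,\ldots,4$. The next lemma shows that if $V$ fails to grow, then $R$ must oscillate.

\begin{lmm}\label{flat}
If $\ve\le10^{-8}$ and $I$ is $\ve$-flat, then $\ee|m(J_3)-m(J_1)|\ge c/\sqrt{\ve}$, where $c$ is a universal constant.
\end{lmm}
\begin{proof}
Let $\sigma^2:=V(I)$. The proof has three steps.

\emph{Step 1: weight can be moved between blocks.} Take $j\ne k$ and let $Z:=(J_j\cup J_k)^c$. Let $\bar U$, $\bar U_j$ and $\bar U_k$ denote $U$, $U_{J_j}$ and $U_{J_k}$ minus their conditional means given $\xi_Z$. Then $\bar U=\bar U_j+\bar U_k$, and $(1-\ve)\sigma^2\le\|\bar U\|_2^2\le\sigma^2$.

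The variable $\bar U_j$ is a function of the coordinates outside $J_k$. The projection of $\bar U$ onto such functions has squared norm $V(J_j\cup J_k)-V(J_k)\le\ve\sigma^2$. So $|\ee\bar U\bar U_j|\le\sqrt{\ve}\sigma\|\bar U_j\|_2$, and similarly for $k$. Adding these bounds gives
\[
(1-\ve)\sigma^2\le\sqrt{\ve}\sigma(2\|\bar U_j\|_2+\sigma).
\]
Thus $\|\bar U_j\|_2\ge\sigma/(4\sqrt{\ve})$. So for $J=J_j$ and this $Z$, the coupling of Lemma~\ref{shift} fails with probability at most $8\sqrt{\ve}h/\sigma$.

\emph{Step 2: some long wall is nearly tight.} Let $a_j:=\max J_j$, and define
\[
\Theta(\xi):=\min_{a\le a_1,\ b>a_3}\bigl(U_{(a,b]}-B(a,b)\bigr)\ge0.
\]
We claim that $\pp(\Theta\ge\Delta)\le1/10$, where $\Delta:=10\sigma$.

Use the coupling with $J=J_4$, $Z=(J_1\cup J_4)^c$ and $h=\Delta$, and let $\Omega$ be the event that it succeeds. Let $y$ and $y'$ be the parts of $\xi$ and $\xi'$ outside $J_1$. Let $\ck^y$ be the set of $x\in\rr^{J_1}$ with $(x,y)\in\ck$. Given $(y,y')$, sample $x'$ uniformly from $\ck^{y'}$, so that $(x',y')$ is uniform in $\ck$.

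On $\Omega$, passing from $y$ to $y'$ raises the sum in every wall that involves both $J_1$ and $J_4$ by an amount in $[0,\Delta]$. It does not affect the other walls that involve $J_1$. Hence $\ck^y\subseteq\ck^{y'}$, and $\Theta(x',y')\ge\Delta$ implies that $x'\in\ck^y$. Also, $U(x',y)=U(x',y')-\Delta$.

Let $\mu:=\ee(U\mid\xi_Z)$. If $\Omega$ holds and $\Theta(x',y')\ge\Delta$, then either $U(x',y')\ge\mu+\Delta/2$, or else $x'\in\ck^y$ and $U(x',y)<\mu-\Delta/2$. On $\Omega$, the conditional law of $x'$, restricted to $\ck^y$, is dominated by the uniform law on $\ck^y$. Therefore
\[
\pp(\Theta\ge\Delta)\le\pp(\Omega^c)+\pp(|U-\mu|\ge\Delta/2)\le80\sqrt{\ve}+\tfrac1{25}\le\tfrac1{10}.
\]

\emph{Step 3: the oscillation.} Now use the coupling with $J=J_2$, $Z=(J_2\cup J_4)^c$ and $h:=\sigma/(100\sqrt{\ve})\ge\Delta$. It fails with probability at most $1/10$. Suppose that it succeeds. Then $R_s(\xi)=R_s(\xi')$ for all $s\in J_1$.

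Take $s\in J_3$. If $(\xi_1,\ldots,\xi_s,y)\in\ck$, then $(\xi'_1,\ldots,\xi'_s,y)$ also lies in $\ck$, and $\Theta\ge h$ at this point. Indeed, the inequalities among the first $s$ coordinates hold because $\xi'\in\ck$. In the other walls the sum does not decrease, and in those that define $\Theta$ it increases by exactly $h$. Consequently
\[
\frac{\psi_s(\xi)}{\psi_s(\xi')}\le q_s(h),\qquad\text{where}\quad q_s(u):=\pp(\Theta(\xi')\ge u\mid\xi'_1,\ldots,\xi'_s).
\]
Since $\Theta$ is concave, $q_s$ is log-concave. As $q_s(0)=1$, this gives $q_s(h)\le q_s(\Delta)^{h/\Delta}$. The sequence $q_s(\Delta)$ is a martingale in $s$, with mean at most $1/10$ by Step~2. So it stays below $1/2$ with probability at least $4/5$.

Thus, with probability at least $7/10$, we have $R_s(\xi)\ge R_s(\xi')+(h/\Delta)\log2$ for all $s\in J_3$. On this event, the values of $m(J_3)-m(J_1)$ at $\xi$ and at $\xi'$ differ by at least $(h/\Delta)\log2=c/\sqrt{\ve}$. These two values have the same law, so the lemma follows.
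\end{proof}

\begin{proof}[Proof of Proposition~\ref{polyprop}]
Divide $\{1,\ldots,4^n\}$ repeatedly into four equal intervals. Let $\phi_k$ be the fraction of the intervals of length $4^k$ that are $\ve$-flat. For each interval $I$ with parts $J_1,\ldots,J_4$,
\[
m(I)\le\frac14\sum_{j=1}^4m(J_j)-\frac14|m(J_3)-m(J_1)|.
\]
Iterate this inequality and apply Lemma~\ref{flat}. Since $m\ge0$, we get
\[
\frac{c}{\sqrt{\ve}}\sum_{k=1}^n\phi_k\le4^{-n}\sum_{s=1}^{4^n}\ee R_s\le\Lambda\log N.
\]
So we can choose $\ve$, depending only on $\Lambda$, such that $\sum_k\phi_k\le n/2$.

The quantity $\log V(I)-\frac14\sum_j\log V(J_j)$ is always nonnegative, and it is at least $\ve/4$ if $I$ is not $\ve$-flat. Averaging over the intervals of each length and summing over the lengths proves the proposition, with $c_\Lambda=\ve/8$.
\end{proof}

\subsection{Existence of good scales}\label{scalesec}
We return to the original units. The hypothesis of Proposition~\ref{polyprop} will follow from the fact that only polynomially many points are available to a geodesic. This is the step that would fail on a tree.

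\begin{prop}\label{fluct}
There is $\alpha>0$ such that $\pp(|X_t|\le t^\alpha)\le1/2$ for all large $t$.
\end{prop}
\begin{proof}
We first reduce to uniform marks. Take the lower semicontinuous version of $\rho$. Generate $z_P$ as the first coordinate of a uniform point $(z_P,u_P)$ under the graph of $\rho$. Let $(l_P,r_P)$ be the component of $\{\rho>u_P\}$ that contains $z_P$, and call it the \emph{label} of $P$. Given the labels, the marks are independent and uniform on them. The integral over $u>0$ of the number of components of $\{\rho>u\}$ is at most the total variation of $\rho$. Hence
\begin{align}\label{room}
\pp(r_P-z_P\le\delta)\le C\delta\quad\text{for all }\delta>0.
\end{align}

A path from $(0,0)$ to $(t,0)$ with nonnegative score has $\ce\le N$. By Lemma~\ref{crude}, with probability tending to one, all paths from $(0,0)$ with $\ce\le N$ have energy at most $Ct$. They then stay within distance $Ct$ of the origin. With probability tending to one, the set $\mathcal{S}$ of points of $\Pi$ in this cylinder has size at most $Ct^{d+1}$. Both events depend only on the positions of the points. We condition on the positions and labels, and assume that these events hold.

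A \emph{chain} is a sequence $\pi=(P_1,\ldots,P_N)$ in $\mathcal{S}$ with increasing times. Put $P_0:=(0,0)$ and $P_{N+1}:=(t,0)$. The score of $\pi$ is the sum of its marks minus the energy of the polygon through $P_0,\ldots,P_{N+1}$. Then $G_t$ is the largest score of a chain. Almost surely the best chain is unique, and so are the best chains to and from each point of $\mathcal{S}$.

Fix $\pi$ and the marks off $\pi$, and let $\xi_i:=z_{P_i}$. Any competing chain can be cut at the points that it shares with $\pi$. So $\pi$ is optimal if and only if, for all $0\le a\le b\le N$, its piece from $P_a$ to $P_{b+1}$ is at least as good as every route between these points that avoids the other points of $\pi$. For $a=b$, this is a condition on the marks off $\pi$; denote the intersection of these conditions by $E_\pi$. For $a<b$, it is a wall as in \eqref{polytope}.

Let $\cg$ be generated by the positions, the labels, the optimal chain, and the marks off that chain. We have shown that given $\cg$, the marks on the optimal chain are uniform in a polytope $\ck$ of the form \eqref{polytope}. Moreover, $G_t-U$ is $\cg$-measurable.

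Next we bound $1/\psi_s$. For a chain $\pi$ and an index $s$, let $E_{\pi,s}$ be the event that $E_\pi$ holds, $(\xi_1,\ldots,\xi_s)$ lies in the projection of $\ck$, and $(\xi_{s+1},\ldots,\xi_N)\in\ck_s$. By Fubini's theorem and the definition of $\psi_s$,
\[
\ee\bigl[1_{\{\pi\text{ is optimal}\}}/\psi_s\bigr]\le\pp(E_{\pi,s}).
\]
On $E_{\pi,s}$, the chain $\pi$ consists of the best chain to $P_s$ followed by the best chain from $P_s$. So each point of $\mathcal{S}$ can play the role of $P_s$ for at most one pair $(\pi,s)$. Summing over all pairs, we get for the optimal chain
\begin{align}\label{count}
\ee\sum_{s=1}^N1/\psi_s\le|\mathcal{S}|\le Ct^{d+1}.
\end{align}

We also need the single-site variances. Given the other coordinates, $\xi_i$ is uniform on an interval with right endpoint $r_i$. So by Jensen's inequality,
\[
\log V(\{i\})\ge-4\,\ee(w_{P_i}\mid\cg)-\log12,\qquad w_P:=-\tfrac12\log(r_P-z_P)\ge0.
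\]
By \eqref{room}, $\ee e^{w_P}<\infty$. On the geodesic, $\sum w_P\le\sum(w_P+1)-\ce$. So Lemma~\ref{crude} shows that $\sum_iw_{P_i}$ has unconditional expectation at most $Ct$.

Finally, $N\ge G_t\ge vt/2$ with probability tending to one, by \eqref{super} and the law of large numbers. Combine these facts with Markov's inequality. For large $t$, there is a $\cg$-measurable event of probability at least $3/4$ on which
\[
N\ge vt/2,\qquad\max_s\ee(1/\psi_s\mid\cg)\le N^{d+2},\qquad\sum_{i=1}^N\ee(w_{P_i}\mid\cg)\le CN.
\]
Since $4^n>N/4$, Proposition~\ref{polyprop} gives $\var(G_t\mid\cg)\ge ct^{4\alpha}$ on this event, for some $\alpha>0$. By Lemma~\ref{shift}, the conditional density of $G_t$ is then at most $Ct^{-2\alpha}$. Thus $\pp(|X_t|\le t^\alpha)\le1/4+Ct^{-\alpha}$.
\end{proof}

We can now produce the scales needed for the BK argument.

\begin{prop}\label{scales}
There are $p\ge2$ and a sequence of $p$-admissible pairs $(\lambda_j,\tau_j)$ such that $\lambda_j\to0$, $\tau_j\to\infty$ and $\tau_j\Gamma(\lambda_j)=1$.
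\end{prop}
\begin{proof}
Fix $q>\max\{2,1/\alpha\}$. Suppose that $\Gamma(\mu)\le C\mu^q$ for all $\mu\in(0,1]$, where $C\ge1$. Then the pair $(\lambda,\lambda^{-q}/C)$ is $q$-admissible for every $\lambda\in(0,1]$. By \eqref{gammadef} and Proposition~\ref{lowertail}, the variables $t^{-1/q}X_t$, $t\ge1$, are tight. This contradicts Proposition~\ref{fluct}. So there are arbitrarily small $\mu_0$ with $\Gamma(\mu_0)\ge\mu_0^q$.

Let $p:=q+1$. For such a $\mu_0$, let $\lambda$ maximize $\Gamma(\mu)/\omega(\mu/\mu_0)$ over $\mu\in(0,1]$. The maximum exists because this function is continuous and, by Lemma~\ref{quadratic}, tends to zero as $\mu\to0$. Since $\omega(KK')\le\omega(K)\omega(K')$, we get
\[
\Gamma(K\lambda)\le\Gamma(\lambda)\frac{\omega(K\lambda/\mu_0)}{\omega(\lambda/\mu_0)}\le\Gamma(\lambda)\omega(K)\quad\text{for }K\le1/\lambda.
\]
Comparing with $\mu=\mu_0$ gives $\Gamma(\lambda)\ge\mu_0^q(\lambda/\mu_0)^p=\lambda^p/\mu_0$. So $(\lambda,1/\Gamma(\lambda))$ is $p$-admissible, and $\lambda^p\le C\mu_0$. Letting $\mu_0\to0$ and using Lemma~\ref{quadratic} completes the proof.
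\end{proof}

\subsection{Coalescence of rays}\label{coalsec}
Call two paths \emph{disjoint} if no point of $\Pi$ belongs to both. We use the BK inequality for marked Poisson processes~\cite{vdb96}, in the following form. Let $\mathcal{A}$ be an event that is preserved by adding points. Let $\mathcal{A}\circ\mathcal{A}$ be the event that the process contains two disjoint finite sets of marked points, each of which realizes $\mathcal{A}$ by itself. Then $\pp(\mathcal{A}\circ\mathcal{A})\le\pp(\mathcal{A})^2$. The inequality is stated in~\cite{vdb96} for bounded regions, and this form follows by an increasing limit.

\begin{prop}\label{meet}
There is $c>0$ such that for all large $j$, the following holds in the units $(1/\lambda_j,\tau_j)$. With probability at least $c$, there do not exist two disjoint vertical rays starting from $\{0\}\times[-\frac12,\frac12]^d$.
\end{prop}
\begin{proof}
Assume that $\lambda_j\le1/2$. In these units,
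\[
\Gamma(1)=1,\qquad\Gamma(1/2)\le2^{-3/2},\qquad\Gamma(2)\le L:=2^p.
\]
We use cells of side $1$. Let $T$ be a large integer. It will depend only on $p$, $d$ and $\rho$, as will all constants below.

\emph{Step 1: one good path.} Let
\[
M:=\max_{x,y\in Q_0}G(1,x;T,y)-v(T-1).
\]
This differs by at most $d$ from a copy of $M(T-1,1)$. Lemma~\ref{cells}(a) and shear invariance give
\[
e^{T-1}\le C\,\ee e^M\sum_ze^{-|z|^2/2T}\le CT^{d/2}\,\ee e^M.
\]
By Lemma~\ref{celltail}, $\ee e^{2M}\le Ce^{LT}$. So the event $\{M\notin[0,LT]\}$ contributes at most $C$ to $\ee e^M$. Hence, if $T$ is large, there is an integer $u\in[0,LT]$ with
\begin{align}\label{one}
\pp(M\ge u)\ge e^{-u+0.9T}.
\end{align}

\emph{Step 2: two good paths.} For a path $\gamma$ on $[0,T]$ that starts in $Q_0$, let
\[
Y(\gamma):=S(\gamma)-vT+\frac{|\gamma(T)|^2}{2T}.
\]
Let $\mathcal{A}$ be the event that $Y(\gamma)\ge u-T/10$ for some such $\gamma$. If $\gamma(T)\in Q_z$, then $Y(\gamma)$ is at most a copy of $M(T,1)$ plus $C-|z|^2/4T$. So by Lemma~\ref{celltail},
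\[
\ee\exp\bigl(\tfrac12\sup_\gamma Y(\gamma)\bigr)\le CT^{d/2}\exp(2^{-3/2}T).
\]
By Markov's inequality and the BK inequality, for large $T$,
\begin{align}\label{two}
\pp(\mathcal{A}\circ\mathcal{A})\le CT^d\exp\bigl(-u+T/10+2^{-1/2}T\bigr)\le\tfrac14e^{-u+0.9T}.
\end{align}

\emph{Step 3: every ray is good.} Let $E_1$ be the event that $G(0,x;1,y)\ge v-C_1$ for all $x,y\in Q_0$. By Lemma~\ref{celltail}, we can choose $C_1$ so that $\pp(E_1)\ge1/2$. Let $E_2:=\{M\ge u\}$. Let $E_3$ be the translate of $\mathcal{R}_T$ by $T$ units of time. Then $\pp(E_3)\ge1/2$ for large $T$, by Lemma~\ref{regular}. These three events depend on the noise in $(0,1]$, $(1,T]$ and $(T,\infty)$ respectively.

Suppose that all three occur, and let $\gamma$ be a vertical ray from $(0,x)$, where $x\in Q_0$. By $E_1$ and $E_2$, there is $y'\in Q_0$ with $G(0,x;T,y')\ge vT+u-C_1$. Put $y:=\gamma(T)$ and $P:=(5T,\gamma(5T))$. Since $\gamma$ is a geodesic up to $P$,
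\[
S(\gamma|_{[0,T]})+G(T,y;P)\ge G(0,x;T,y')+G(T,y';P).
\]
By $E_3$, Lemma~\ref{straight}(b) applies with $\mathbb{T}=\zz$ and $B=1$ to the part of $\gamma$ after time $T$. For large $T$, it gives
\[
G(T,y;P)-G(T,y';P)\le\frac{|y|^2}{2T}+CT^{7/8}.
\]
Therefore $Y(\gamma|_{[0,T]})\ge u-C_1-CT^{7/8}\ge u-T/10$.

So on $E_1\cap E_2\cap E_3$, the existence of two disjoint vertical rays from $\{0\}\times Q_0$ implies $\mathcal{A}\circ\mathcal{A}$. The event $\mathcal{A}\circ\mathcal{A}$ depends only on the noise in $(0,T]$. By \eqref{one}, \eqref{two} and independence,
\[
\pp\bigl((E_1\cap E_2\cap E_3)\setminus(\mathcal{A}\circ\mathcal{A})\bigr)\ge\tfrac12\bigl(\tfrac12-\tfrac14\bigr)e^{-u+0.9T}\ge\tfrac18e^{-LT}.
\]
This bound does not depend on $j$.
\end{proof}

\begin{cor}\label{coalesce}
Almost surely, any two vertical rays share infinitely many points of $\Pi$, and they coincide from some time on.
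\end{cor}
\begin{proof}
Work in the original units. Let $\mathcal{N}_k$ be the event that there are two disjoint vertical rays starting at time $k\in\zz$. These events increase with $k$ and have the same probability. Their union $\mathcal{N}$ is the event that some two vertical rays share only finitely many points of $\Pi$. So $\pp(\mathcal{N})=\pp(\mathcal{N}_0)$.

The cube in Proposition~\ref{meet} has side $\sqrt{\tau_j/\lambda_j}$ in the original units, and this tends to infinity. Hence $\pp(\mathcal{N}_0)\le1-c$. But $\mathcal{N}$ is invariant under translations, and $\Pi$ is ergodic. So $\pp(\mathcal{N})=0$. Finally, two rays coincide between any two points of $\Pi$ that they share, by the uniqueness of geodesics.
\end{proof}

\subsection{The global solution}\label{finalsec}
We first reduce to $\theta=0$. In \eqref{evolve}, write $g(x)=\theta\cdot x+g_0(x)$ and $\gamma(r)=\tilde\gamma(r)-\theta r/2$. Expanding the energy gives
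\[
\Phi_{s,t}g(x)=\tilde\Phi_{s,t}\tilde g(x+\theta t/2)+\theta\cdot x+|\theta|^2(t-s)/4.
\]
Here $\tilde\Phi$ is driven by the sheared process, and $\tilde g(x):=g_0(x-\theta s/2)$. This transformation turns \eqref{basin} into the same condition with $\theta=0$. So it suffices to prove Theorem~\ref{mainthm} for $\theta=0$. Similarly, it suffices to prove Theorem~\ref{raythm} for $q=0$.

We return to reversed time and fix one choice of admissible units. By Lemma~\ref{regular}, almost surely the hypothesis of Lemma~\ref{straight} holds with $\mathbb{T}=\rr$ and some finite $T_0$. The same is true after any integer translation of time. We fix a configuration with this property for which Corollary~\ref{coalesce} also holds. In the rest of the proof, constants may depend on this configuration. When dealing with a bounded set of starting points, we may assume that their times are nonnegative.

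\begin{lmm}\label{compact}
Let $(P_n)$ be a bounded sequence, let $T_n\to\infty$, and let $y_n=o(T_n)$. Let $\gamma_n$ be a geodesic from $P_n$ to $(T_n,y_n)$. Then there are a subsequence and a vertical ray $\gamma$ such that each finite piece of $\gamma$ is contained in $\gamma_n$ for all large $n$ in the subsequence. If all $P_n$ are equal to $P$, then $\gamma$ can be taken to start at $P$.
\end{lmm}
\begin{proof}
By Lemma~\ref{straight}(a), we have $\limsup_n|\gamma_n(t)|\le Ct^{7/8}$ for every large $t$. So up to time $t$, only finitely many points of $\Pi$ are available to the paths $\gamma_n$. By a diagonal argument, there is a subsequence along which the set of points of $\Pi$ visited up to any given time is eventually constant.

If $\gamma_n$ visits no point of $\Pi$ during $(t,2t]$, then its excess over this interval is $-vt$. For large $t$ and then large $n$, this contradicts the bound $|X|\le B\err$. So the limiting set of points is infinite. The polygon $\gamma$ through it, started from $P$ if all $P_n=P$, has the required property. It is a ray, and $|\gamma(t)|\le Ct^{7/8}$ for large $t$.
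\end{proof}

\begin{proof}[Proof of Theorem~\ref{raythm}]
Lemma~\ref{compact} gives a vertical ray from every point. By Corollary~\ref{coalesce}, any two vertical rays coalesce.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $O:=(0,0)$. For any point $P$, choose vertical rays from $P$ and from $O$, and a later point $P_*\in\Pi$ that lies on both. Define
\[
h(P):=G(P;P_*)-G(O;P_*).
\]
This does not depend on the choices. Indeed, any finitely many vertical rays pass through a common later point, and equality holds in \eqref{super} along each of them. We will show that $h_0(t,x):=h(-t,x)$ has the required properties.

By \eqref{super}, we have $h(P)\ge G(P;P')+h(P')$ whenever $P'$ is later than $P$. Equality holds if $P'$ lies on a vertical ray from $P$. This is the evolution equation in part (a).

Next, let $P'$ be the point at time $t$ on a vertical ray from $(s,x)$. The preceding paragraph gives
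\[
h(s,x)-h(s,x')\le G(s,x;P')-G(s,x';P').
\]
Apply Lemma~\ref{straight}(b) to the pairs $(x,0)$ and $(0,x)$, with $t=R|x|$ for a fixed $R\ge1$. We get $|h(s,x)-h(s,0)|\le2|x|/R+o(|x|)$ as $|x|\to\infty$. Since $R$ is arbitrary, $h(s,\cdot)$ has slope zero.

For part (b), define
\[
F_n(P):=\sup_y\bigl(G(P;T_n,y)+g_n(y)\bigr).
\]
We must show that $F_n(P)-F_n(O)=h(P)$ on a given bounded set, for all large $n$. Suppose not. Then along a subsequence there are bounded points $P_n$ at which equality fails.

For $P$ in a bounded set, the bound $|X|\le B\err$ and \eqref{basin} give
\[
G(P;T_n,y)+g_n(y)=vT_n-(1+o(1))\frac{|y|^2}{T_n}+o(T_n),
\]
uniformly in $y$. So the supremum defining $F_n(P)$ is attained, and every maximizer is $o(T_n)$. Let $\gamma_n$ and $\gamma'_n$ be geodesics from $P_n$ and from $O$ to such maximizers. Let $\gamma''_n$ be a vertical ray from $P_n$, stopped so late that Lemma~\ref{compact} applies to it.

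Apply Lemma~\ref{compact} to these three sequences in turn. By Corollary~\ref{coalesce}, the three limiting rays pass through a common point $P_*\in\Pi$, which we may take to be later than $O$ and all the $P_n$. So for large $n$ in a subsequence, $\gamma_n$, $\gamma'_n$ and $\gamma''_n$ all pass through $P_*$. From the first two paths,
\[
F_n(P_n)-F_n(O)=G(P_n;P_*)-G(O;P_*).
\]
The point $P_*$ lies on a vertical ray from $P_n$ and on a vertical ray from $O$. So the right side equals $h(P_n)$. This contradiction proves (b).

Finally, take $g_n=0$. Part (b) shows that $h$ is a measurable function of the noise. It also shows that $h(s,\cdot)$ is continuous, since $F_n(s,\cdot)$ is.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
We use the original direction of time. By Theorem~\ref{mainthm}(b), the function $h_\theta(t,\cdot)-h_\theta(t,0)$ depends only on the noise before time $t$, and its law does not depend on $t$. Together with part (a), this shows that $\nu_\theta$ is stationary.

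The operators $\Phi_{0,t}$ and $\Phi_{-t,0}$ have the same law. By part (b), almost surely both $\Phi_{-t,0}g-\Phi_{-t,0}g(0)$ and $\Phi_{-t,0}g'-\Phi_{-t,0}g'(0)$ coincide with $h_\theta(0,\cdot)$ on $D$ for all large $t$. This proves the two convergence statements. If $\nu$ is stationary, integrate the first of them over $g$ with respect to $\nu$. We find that $\nu$ and $\nu_\theta$ have the same marginal on every compact set, so $\nu=\nu_\theta$.
\end{proof}

\end{document}
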